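# A finitely axiomatizable ω-categorical theory without the strict order property

Claude

*Autonomous unpublished manuscript*

**Abstract.** Macpherson conjectured in 1991 that every finitely axiomatizable ω-categorical theory has the strict order property. We disprove this. The model completion of the theory of vector spaces over a finite field with two alternating bilinear forms is finitely axiomatizable, ω-categorical and supersimple of SU-rank 1. There are also counterexamples in the language of groups. More generally, every countable totally categorical structure is a reduct of a finitely axiomatizable, ω-categorical, supersimple structure. We also determine which theories of generic alternating multilinear forms over finite fields are finitely axiomatizable.

## 1. Introduction

Throughout, an ω-categorical theory is complete and has infinite models. A theory has the *strict order property* (SOP) if some model has a definable preorder on tuples with an infinite strict chain. Simple theories do not have SOP.

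The familiar finitely axiomatizable ω-categorical theories all have SOP. Examples are dense linear orders, atomless Boolean algebras, and existentially closed posets and semilattices [AB].

**Conjecture (Macpherson [M]).** Every finitely axiomatizable ω-categorical theory has SOP.

### Previous results

- Zilber [Z] proved that no totally categorical theory is finitely axiomatizable. Cherlin, Harrington and Lachlan [CHL] extended this to ω-stable ω-categorical theories.
- Ahlbrandt and Ziegler [AZ], in the almost strongly minimal case, and Hrushovski [H], in general, showed that a totally categorical theory is finitely axiomatizable modulo the scheme of infinity.
- Macpherson [M] proved his conjecture for theories with trivial algebraic closure.
- Lippel [L] studied the weaker question of whether a finitely axiomatizable ω-categorical theory can be simple. He excluded this in several cases, under an assumption on algebraic closure called the Mazoyer hypothesis.
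- Djordjević [D] refuted a stronger variant of the conjecture.
- Macpherson and Tent [MT] showed that Baudisch's groups $D(d)$, $d\ge2$, are not pseudofinite. These groups are ω-categorical and supersimple of SU-rank 1 [Bau], and they belong to a family constructed by Apps [Ap].

The last result is the closest to ours. It shows that one sentence of a simple ω-categorical theory can force infinity. To refute the conjecture, one sentence must imply the whole theory.

### New results

Fix a finite field $F=\mathbb F_q$ and $d\ge1$. We describe $F$-vector spaces with alternating bilinear forms $\beta_1,\dots,\beta_d$ in a finite language. It consists of $0$, $+$, the scalar multiplications, and a binary relation "$\beta_i(x,y)=\lambda$" for each $i\le d$ and $\lambda\in F$. These structures, which we call *spaces*, are axiomatized by a finite universal theory $U_{q,d}$.

Let $T_{q,d}$ be $U_{q,d}$ together with $\exists x\,(x\ne0)$ and the axiom

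$$\forall a_1\dots a_d\ \Big(\bigvee_i a_i\neq 0\ \longrightarrow\ \exists x\ \sum_i\beta_i(a_i,x)\neq0\Big).\tag{N}$$

**Theorem A.** For $d\geq2$, the finite theory $T_{q,d}$ is the model completion of $U_{q,d}$. It is complete, ω-categorical and supersimple of SU-rank 1. Hence Macpherson's conjecture is false, and simple finitely axiomatizable ω-categorical theories exist.

**Theorem B.** For each odd prime $p$ and each $d\ge2$, the complete theory of Baudisch's group $D(d)$ of exponent $p$ is axiomatized by one sentence in the language of groups.

**Theorem C.** Let $M$ be a countable totally categorical structure. There is a structure $M^+$ on the same universe, in a finite language, such that:

- every relation of $M$ is $\emptyset$-definable in $M^+$;
- $\operatorname{Th}(M^+)$ is finitely axiomatizable, ω-categorical and supersimple of finite SU-rank.

**Theorem D.** Let $k\ge2$ and $d\ge1$. The model completion of the theory of $\mathbb F_q$-spaces with $d$ alternating $k$-linear forms is finitely axiomatizable if and only if $k=2$ and $d\geq 2$.

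What is new in Theorems A and B is finite axiomatizability. For $q$ an odd prime, the structures themselves, with their ω-categoricity and supersimplicity, are known from [Ap, Bau]. The dimension count that excludes finite models is a form of the counting argument in [MT]. We prove these properties directly from our axioms, so the counterexample can be checked without those papers.

### Method

We follow the strategy Adler [Ad] used for pseudocomplemented semilattices, which goes back to Albert and Burris [AB]. Existential closedness is reduced to realizing finite extensions of finite substructures. Each extension is broken into minimal steps. Each step, however large the substructure, is then guaranteed by an $\forall\exists$-axiom about a bounded number of its elements.

In [Ad] the axioms include density conditions, and these produce SOP. Here a minimal step is a system of linear equations. If the system has no solution, a single linear combination of the equations shows this. By bilinearity, that combination involves only $d$ vectors. So (N) guarantees all steps at once, and no order is needed.

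We use basic stability and simplicity theory as in [TZ].

## 2. The finite axiomatization

Write $V^*$ for the dual of $V$. Given a space $A$ and $f=(f_1,\dots,f_d)\in(A^*)^d$, let $A[f]$ be the vector space $A\oplus Fe$ with the forms

$$\beta_i(a+\lambda e,\ b+\mu e)=\beta_i(a,b)+\mu f_i(a)-\lambda f_i(b).$$

These forms are alternating and bilinear, and $\beta_i(a,e)=f_i(a)$. Every extension of $A$ in which $A$ has codimension one is of this kind.

**Lemma 1.** Every space embeds in a model of $T_{q,d}$.

*Proof.* Passing to $A[0]$, we may assume that the space $A$ is nonzero. Let $(a_1,\dots,a_d)\in A^d$ with $a_j\ne0$. Choose $f_j$ with $f_j(a_j)=1$, and put $f_i=0$ for $i\neq j$. In $A[f]$ the vector $e$ witnesses (N) for this tuple.

Witnesses persist in extensions. So the union of a chain of such steps is a space $A'\supseteq A$ containing witnesses for all nonzero tuples from $A$. The union of $A\subseteq A'\subseteq A''\subseteq\cdots$ is a model. ∎

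**Example.** For $d=2$, the infinite binary tree gives an explicit model. Take a basis $e_1,e_2,\dots$ and set

$$\beta_1(e_n,e_{2n})=1,\qquad \beta_2(e_n,e_{2n+1})=1.$$

Give the reversed pairs the value $-1$, and let all other values on pairs of basis vectors be $0$. To check (N), let $e_n$ be the last basis vector occurring in $a_1$ or $a_2$. Say it occurs in $a_i$ with coefficient $\lambda\ne0$. Then $x=e_{2n+i-1}$ gives $\beta_1(a_1,x)+\beta_2(a_2,x)=\lambda$.

**Lemma 2.** Let $K$ be a finite-dimensional vector space and $\Phi:K\to V^*$ an injective linear map. For every $f\in K^*$, the set

$$\{x\in V:\ \Phi(t)(x)=f(t)\text{ for all }t\in K\}$$

is a coset of a subspace of codimension $\dim K$.

*Proof.* Define a linear map $\rho:V\to K^*$ by $\rho(x)(t)=\Phi(t)(x)$. If its image were a proper subspace, some nonzero $t\in K$ would be annihilated by the whole image. This would give $\Phi(t)=0$. So $\rho$ is onto, and the set in question is $\rho^{-1}(f)$. ∎

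From now until Section 6, assume $d\ge2$.

**Lemma 3.** Let $V\models T_{q,d}$. Then $V$ is infinite. For every finite subspace $A\le V$ and every $f\in(A^*)^d$, there is $x\in V\setminus A$ with

$$\beta_i(a,x)=f_i(a)\qquad(a\in A,\ 1\le i\le d).$$

*Proof.* Axiom (N) says that the linear map

$$\Phi:V^d\to V^*,\qquad \Phi(a_1,\dots,a_d)=\sum_i\beta_i(a_i,\cdot)$$

is injective. If $V$ had finite dimension $n$, we would have $n\geq1$ and $dn\le n$. So $V$ is infinite.

Apply Lemma 2 to $K=A^d$ and the functional $(a_1,\dots,a_d)\mapsto\sum_i f_i(a_i)$. The solutions of the required equations form a coset of a subspace of finite codimension. This coset is infinite, so it is not contained in $A$. ∎

**Proposition 4.** $T_{q,d}$ is complete and ω-categorical, has quantifier elimination, and is the model completion of $U_{q,d}$.

*Proof.* Let $V,V'$ be models, and let $\sigma:A\to A'$ be an isomorphism between finite subspaces of them. The zero subspaces give one such isomorphism.

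Given $u\in V\setminus A$, Lemma 3 provides $u'\in V'\setminus A'$ with $\beta_i(\sigma a,u')=\beta_i(a,u)$ for all $a\in A$ and all $i$. Since the forms are alternating, $u\mapsto u'$ extends $\sigma$ to an isomorphism $A\oplus Fu\to A'\oplus Fu'$. The same holds with $V$ and $V'$ exchanged.

Thus the isomorphisms between finite subspaces form a nonempty back-and-forth system. Every finitely generated substructure is a finite subspace, so this gives completeness and quantifier elimination. It also shows that any two countable models are isomorphic. By Lemma 1, the theory is consistent and is the model completion of $U_{q,d}$. ∎

## 3. Simplicity

Work in a monster model of a complete theory, with imaginaries. A sequence of sets is *$n$-inconsistent* if any $n$ of them with distinct indices have empty intersection.

Call a definable set $X$ *thin* if, for every formula $\varphi(x,y)$ and every $n$, there is no $n$-inconsistent sequence of infinite subsets of $X$ defined by instances $\varphi(x,b_j)$, $j<\omega$.

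**Lemma 5.**

1. Finite sets, definable subsets of thin sets, and finite unions of thin sets are thin.
2. Suppose there is a definable finite-to-finite correspondence between cofinite subsets of $X$ and $Y$. If $Y$ is thin, so is $X$.

*Proof.* Only unions need comment in (1). Given a sequence of infinite subsets of a finite union, infinitely many of them meet the same member of the union in an infinite set.

For (2), by (1) we may assume that the correspondence $R$ projects onto $X$ and $Y$. By compactness, its fibres have size at most some $m$. Let $(X_j)$ be an $n$-inconsistent sequence of uniformly definable infinite subsets of $X$. The images $R(X_j)$ are infinite and uniformly definable. Each point of $Y$ lies in at most $m(n-1)$ of them, contradicting thinness of $Y$. ∎

**Lemma 6.** Suppose that for every finite real tuple $a$ there are imaginaries $a_1,\dots,a_m$ such that $a\in\operatorname{dcl}(a_1,\dots,a_m)$ and each $a_i$ lies in a thin set $X_i$ definable over $a_{<i}=(a_1,\dots,a_{i-1})$. Then the theory is supersimple, and $\operatorname{SU}(a)\le m$.

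*Proof.* Let $B$ be any set of parameters. Choose a finite $B_0\subseteq B$ such that, for each $i$, if $a_i\in\operatorname{acl}(Ba_{<i})$ then $a_i\in\operatorname{acl}(B_0a_{<i})$.

We claim that $\operatorname{tp}(a_i/Ba_{<i})$ does not divide over $B_0a_{<i}$. This is clear if $a_i$ is algebraic over $B_0a_{<i}$. Otherwise, each formula in the type meets $X_i$ in an infinite set. So do all its conjugates over $B_0a_{<i}$. By thinness, no infinite sequence of these conjugates is $n$-inconsistent. This proves the claim.

In any theory, if $\operatorname{tp}(c/B)$ does not divide over $B_0$ and $\operatorname{tp}(c'/Bc)$ does not divide over $B_0c$, then $\operatorname{tp}(cc'/B)$ does not divide over $B_0$ [TZ, §7.1]. By induction, $\operatorname{tp}(a_1\dots a_m/B)$ does not divide over $B_0$. Hence neither does $\operatorname{tp}(a/B)$.

So every finitary type does not divide over some finite subset of its domain, and the theory is supersimple. Thinness gives $\operatorname{SU}(a_i/a_{<i})\le1$, and the Lascar inequalities give $\operatorname{SU}(a)\le m$. ∎

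**Lemma 7.** The universe of a monster model of $T_{q,d}$ is thin.

*Proof.* Suppose each $\varphi(x,b_j)$, $j<\omega$, has infinitely many solutions, and fix $n$. We find $n$ of these formulas with a common solution.

Consider pairs $(C,J)$ where $C$ is a finite subspace, $J\subseteq\omega$ is infinite, and all $b_j$ with $j\in J$ have the same type over $C$. Such pairs exist by ω-categoricity. Choose one that minimizes the common linear dimension $r$ of these tuples $b_j$ over $C$.

Let $C'\supseteq C$ be a finite subspace. Only finitely many $b_j$ with $j\in J$ have dimension less than $r$ over $C'$. Otherwise infinitely many of them would share a type over $C'$, contradicting minimality.

We can therefore choose distinct $j_1,\dots,j_n\in J$ successively so that the subspaces $A_t=C+\operatorname{span}(b_{j_t})$ satisfy

$$A_t\cap(A_1+\dots+A_{t-1})=C\qquad(2\le t\le n).\tag{1}$$

Let $\sigma_t:A_t\to A_1$ be the isomorphism that fixes $C$ pointwise and sends $b_{j_t}$ to $b_{j_1}$. Choose $u\notin A_1$ satisfying $\varphi(x,b_{j_1})$.

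For each $i$, the functionals $a\mapsto\beta_i(\sigma_ta,u)$ on the subspaces $A_t$ agree on $C$. By (1), they have a common linear extension $f_i$ to $A=A_1+\dots+A_n$. Lemma 3 gives $v\notin A$ with $\beta_i(a,v)=f_i(a)$ for all $a\in A$ and all $i$.

Each $\sigma_t$ now extends to an isomorphism $A_t\oplus Fv\to A_1\oplus Fu$ sending $v$ to $u$. By quantifier elimination, $\varphi(v,b_{j_t})$ holds for all $t\le n$. ∎

**Proof of Theorem A.** Combine Proposition 4 with Lemmas 6 and 7, taking $a_1,\dots,a_m$ to be the coordinates of $a$. The rank is exactly 1 because the models are infinite. ∎

By Lemma 3 and quantifier elimination, algebraic closure in $T_{q,d}$ is linear span. So Macpherson's theorem on trivial algebraic closure does not apply. Lemma 3 also shows that $\beta_1(x,y)=0$ has the independence property, so the theory is unstable.

## 4. Groups

Let $p$ be an odd prime. Let $\gamma_{p,d}$ be a sentence saying that $G$ is a group whose centre $Z$ satisfies the following.

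- **(G1)** $G$ has exponent $p$, all commutators lie in $Z$, $|Z|=p^d$, and $G\ne Z$.
- **(G2)** If $1\le r\le d$, the elements $g_1,\dots,g_r$ are linearly independent in $G/Z$, and $z_1,\dots,z_r\in Z$, then some $x$ satisfies $[g_j,x]=z_j$ for all $j\le r$.

Condition (G2) consists of the first $d$ instances of an infinite axiom scheme of Saracino and Wood [SW].

**Proof of Theorem B.** For a space $V$ over $\mathbb F_p$, put $\beta=(\beta_1,\dots,\beta_d)$. Let $G(V)$ be the group on $V\times\mathbb F_p^d$ with multiplication

$$(v,z)(w,z')=\big(v+w,\ z+z'+\tfrac12\beta(v,w)\big).$$

It has exponent $p$, and $[(v,z),(w,z')]=(0,\beta(v,w))$. If $V\models T_{p,d}$, then (N) shows that the centre is $0\times\mathbb F_p^d$, and Lemma 3 gives (G2). So $G(V)\models\gamma_{p,d}$.

Conversely, let $G\models\gamma_{p,d}$. By Baer's correspondence [Bae], the operation $g+h=gh[g,h]^{-1/2}$ makes $G$ an $\mathbb F_p$-vector space. The centre is a subspace, the commutator is alternating and bilinear, and $gh=g+h+\frac12[g,h]$.

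Choose a complement $V$ to $Z$, and identify $Z$ with $\mathbb F_p^d$. The coordinates of the commutator make $V$ a nonzero space, and $G\cong G(V)$.

A nonzero tuple $(a_1,\dots,a_d)\in V^d$ spans a subspace $A$ of dimension at most $d$. By (G2), every linear map $A\to\mathbb F_p^d$ has the form $\beta(\cdot,x)$ for some $x\in V$. In particular, some $x$ satisfies $\sum_i\beta_i(a_i,x)\ne0$. Hence $V\models T_{p,d}$.

Thus $\gamma_{p,d}$ has no finite model and exactly one countable model, namely $G(V)$ for the countable $V\models T_{p,d}$. So it axiomatizes a complete ω-categorical theory. This $V$ is the Fraïssé limit of the finite spaces, and the corresponding group $G(V)$ is Baudisch's $D(d)$ [Bau, MT]. ∎

The group $G(V)$ is interpreted on finitely many copies of $V$. Lemmas 5–7 therefore also recover Baudisch's result that it is supersimple of SU-rank 1.

## 5. Expanding totally categorical structures

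We use the following published results about a countable totally categorical structure $M$. For (F2)–(F4), see [CHL, Z] and the accounts in [AZ, P].

- **(F1)** $M$ is interdefinable with a structure in a finite language. In that language its theory is axiomatized by one sentence together with the scheme of infinity [H].
- **(F2)** $M$ is ω-stable of finite Morley rank. Any two strongly minimal sets in $M^{eq}$ have cofinite subsets in definable finite-to-finite correspondence, using parameters.
- **(F3)** (Coordinatization.) If $B\subseteq M^{eq}$ is finite and the tuple $a$ is not algebraic over $B$, then some element of $\operatorname{acl}^{eq}(Ba)$ has Morley rank 1 over $B$.
- **(F4)** (Classification of strictly minimal sets.) After naming finitely many elements, there is a $\emptyset$-definable strongly minimal set $P$ in $M^{eq}$ of one of two kinds. Either $\operatorname{Aut}(M)$ induces $\operatorname{Sym}(P)$ on it, or $P$ is the projective space of an infinite vector space $W$ over a finite field and the induced group contains $\operatorname{PGL}(W)$.

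The affine case of the classification is absorbed into (F4) by localizing at a point.

The plan is to put two generic forms on the geometry that controls $M$. They will replace the scheme of infinity in (F1). We need a standard lifting lemma, whose proof we include. We write $\equiv$ for equality of types.

**Lemma 8.** Let $M$ be countable, ω-categorical and ω-stable. Let $D$ be $\emptyset$-definable in $M^{eq}$, and let $D_0$ be $D$ equipped with all relations that are $\emptyset$-definable in $M^{eq}$.

1. Every automorphism of $D_0$ is induced by an automorphism of $M$.
2. For every finite tuple $a$ from $M$ there is a finite tuple $c$ from $D$ such that every automorphism of $D_0$ fixing $c$ is induced by an automorphism of $M$ fixing $a$. The length of $c$ can be bounded in terms of the length of $a$.

*Proof.* Call a finite tuple $c$ from $D$ a *support* of $a$ if $a'\equiv_c a$ implies $a'\equiv_D a$ for all $a'$ in $M$.

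Supports exist. Choose $c$ so that $\operatorname{tp}(a/c)$ has the same Morley rank and degree as $\operatorname{tp}(a/D)$. Then $\operatorname{tp}(a/D)$ is its only extension to $D$ of that rank. If $a'\equiv_ca$, some automorphism over $c$ sends $a$ to $a'$. It preserves $D$ setwise, so $\operatorname{tp}(a'/D)$ has the same rank and equals $\operatorname{tp}(a/D)$.

Automorphisms carry supports to supports. Hence ω-categoricity gives the bound on lengths.

Fix $g\in\operatorname{Aut}(D_0)$. Call a pair $(a,a')$ *good* if $az\equiv a'g(z)$ for every finite tuple $z$ from $D$. The empty pair is good.

*Claim. If $c$ supports $a$ and $ac\equiv a'g(c)$, then $(a,a')$ is good.*

Given $z$, we have $cz\equiv g(c)g(z)$. So there is $a''$ with $a''cz\equiv a'g(c)g(z)$. Then $a''\equiv_ca$, and therefore $az\equiv a''z\equiv a'g(z)$. This proves the claim.

Now let $(a,a')$ be good and let $b\in M$. Choose a support $c$ of $ab$. Since $ac\equiv a'g(c)$, there is $b'$ with $abc\equiv a'b'g(c)$. By the claim, $(ab,a'b')$ is good. The same argument with $g^{-1}$ extends good pairs on the other side.

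By back-and-forth, every good pair extends to an automorphism of $M$ inducing $g$. Starting from the empty pair gives (1). If $g$ fixes a support of $a$, then $(a,a)$ is good by the claim, which gives (2). ∎

### Proof of Theorem C

We may name finitely many elements of $M^{eq}$, naming an imaginary by a predicate for its equivalence class. This preserves total categoricity. So assume that $P$ is as in (F4).

**Step 1: a set to carry the forms.** We find a $\emptyset$-definable set $D$ in $M^{eq}$, identified with a vector space $W$ over some $\mathbb F_q$, and a nonzero $e\in W$, such that:

- **(a)** every relation of the induced structure $D_0$ is $\emptyset$-definable in the pointed vector space $(W,e)$;
- **(b)** cofinite subsets of $D$ and $P$ are in definable finite-to-finite correspondence.

The vector space operations need not be definable in $M$.

If the group induced on $P$ is $\operatorname{Sym}(P)$, take $D=P$ with any $\mathbb F_2$-vector space structure and any $e\neq0$.

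In the projective case, choose $0\ne e\in W$ and name the point $\langle e\rangle$. Consider the ordered pairs of distinct points of $P\setminus\{\langle e\rangle\}$ that are collinear with $\langle e\rangle$. They form a $\emptyset$-definable set, and

$$v\longmapsto(\langle v\rangle,\langle v+e\rangle)$$

is a bijection from $W\setminus\mathbb F_qe$ onto it. Obtain $D$ by adding $q$ distinct $\emptyset$-definable imaginaries, which stand for the elements of $\mathbb F_qe$.

Under the resulting identification of $D$ with $W$, every linear automorphism fixing $e$ is induced by an automorphism of $M$. Since $(W,e)$ is ω-categorical, (a) follows. Projection to the first coordinate gives (b).

By (a), $D_0$ is strongly minimal and ω-categorical, hence totally categorical. By (F1), there are finitely many relations $Q_1,\dots,Q_s$ of $D_0$ from which all the others are definable. Also by (F1), we may assume that $M$ has a finite language and that its theory is axiomatized by a sentence $\sigma$ together with the scheme of infinity.

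**Step 2: the expansion.** Put two forms on $W$ making it the countable model of $T_{q,2}$. Let $D_1$ be this structure with the constant $e$.

All one-dimensional spaces are isomorphic by maps matching any chosen generators, so all nonzero vectors have the same type in $T_{q,2}$. Hence $\operatorname{Th}(D_1)$ is ω-categorical and is axiomatized by $T_{q,2}\cup\{e\ne0\}$.

Write $D=E/{\sim}$, where $E\subseteq M^n$ and $\sim$ are $\emptyset$-definable. Let $M^+$ be $M$ expanded by the pullbacks to $E$ of the basic relations of $D_1$ and of the graphs of its operations and constants.

**Step 3: the axioms.** Let $\Sigma$ be the finite theory stating that:

1. $\sigma$ holds, and $\sim$ is an equivalence relation on $E$;
2. the new relations are $\sim$-invariant relations on $E$, and they define a model of $T_{q,2}\cup\{e\ne0\}$ on $E/{\sim}$;
3. for each $j\le s$, a fixed definition of $Q_j$ in $M$ and a fixed definition of $Q_j$ in $(W,e)$ define the same relation on $E/{\sim}$.

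Clearly $M^+\models\Sigma$. By item 2 and Lemma 3, every model of $\Sigma$ is infinite.

Let $N^+$ be a countable model of $\Sigma$. Its reduct to the language of $M$ is an infinite model of $\sigma$, so we may assume that this reduct is $M$. The new relations of $N^+$ then define a second structure $D_1'$ on $D$.

By item 2 there is an isomorphism $g:D_1'\to D_1$. By item 3, $g$ preserves every $Q_j$, so $g\in\operatorname{Aut}(D_0)$. Lemma 8 lifts $g$ to an automorphism of $M$, and this lift is an isomorphism $N^+\to M^+$.

Thus $\Sigma$ is complete and ω-categorical, and it axiomatizes $\operatorname{Th}(M^+)$.

**Step 4: $D$ is thin in $\operatorname{Th}(M^+)$.** Let $Y\subseteq D$ be definable in $M^+$ over a real tuple $a$, and take $c$ as in Lemma 8(2). By (a), every $g\in\operatorname{Aut}(D_1/c)$ is an automorphism of $D_0$. So $g$ lifts to an automorphism of $M$ fixing $a$.

The lift preserves the new relations, so it is an automorphism of $M^+$. Hence $g(Y)=Y$. Since $D_1$ is ω-categorical, $Y$ is definable over $c$ in $D_1$.

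The length of $c$ is bounded in terms of the length of $a$. Up to equivalence, $D_1$ has only finitely many formulas in a given finite tuple of variables. So the subsets of $D$ defined by instances of one $M^+$-formula are all defined by instances of finitely many $D_1$-formulas.

If $D$ were not thin, a witnessing sequence could be found in $M^+$, which is ω-saturated. An infinite subsequence would consist of instances of a single $D_1$-formula. This contradicts Lemma 7.

**Step 5: supersimplicity.** By (b) and Lemma 5, $P$ is thin in $\operatorname{Th}(M^+)$. By (F2) and Lemma 5, so is every strongly minimal set of $M^{eq}$. Taking finite unions, so is every definable set of $M^{eq}$ of Morley rank at most 1.

Let $a$ be a finite tuple from $M$. Apply (F3) repeatedly in $M$ to obtain $a_1,a_2,\ldots\in\operatorname{acl}^{eq}(a)$, with each $a_i$ of Morley rank 1 over $a_{<i}$. The Morley rank of $a$ over these elements drops at each step. So $a\in\operatorname{acl}(a_1,\dots,a_r)$ for some $r$. Put $a_{r+1}=a$.

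Each $a_i$ lies in an $a_{<i}$-definable set that is thin in $\operatorname{Th}(M^+)$. Every finitary type over $\emptyset$ is realized in $M^+$, so the hypothesis of Lemma 6 holds. Therefore $\operatorname{Th}(M^+)$ is supersimple of finite SU-rank. ∎

## 6. Multilinear forms

We now prove Theorem D. Let $U$ be the finite universal theory of $F$-spaces with alternating $k$-linear forms $\omega_1,\dots,\omega_d$, where $k\ge2$ and $d\ge1$. For $V\models U$, define

$$\Phi:(\Lambda^{k-1}V)^d\to V^*,\qquad \Phi(t)(x)=\sum_i\omega_i(t_i\wedge x).$$

We have $\Lambda^k(A\oplus Fe)=\Lambda^kA\oplus(\Lambda^{k-1}A\wedge e)$. So extensions of the forms from $A$ to $A\oplus Fe$ correspond to linear functionals on $K_A=(\Lambda^{k-1}A)^d$.

Let $E_n$ be the following first-order statement:

> For every subspace $A$ of dimension at most $n$ and every $f\in K_A^*$, there is $x\notin A$ with $\Phi(t)(x)=f(t)$ for all $t\in K_A$.

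The chain argument of Lemma 1 and the back-and-forth argument of Proposition 4 show that $T^*=U\cup\{E_n:n<\omega\}$ is the model completion of $U$. Its models are infinite, and $\Phi$ is injective in each of them. By compactness, $T^*$ is finitely axiomatizable if and only if $U\cup\{E_n\}$ implies $T^*$ for some $n$.

**Case $k=2$, $d\ge2$.** This is Theorem A.

**Case $k=2$, $d=1$.** Take a nondegenerate symplectic space of dimension $2n+2$. By Lemma 2, each system of equations in $E_n$ has at least $q^{n+2}>|A|$ solutions. So $U\cup\{E_n\}$ has a finite model and does not imply $T^*$.

**Case $k\ge3$.** Fix $n$ and $V\models T^*$. Using the extension axioms, choose linearly independent vectors $u_{j,l}$, for $1\le j\le n+1$ and $1\le l\le k-1$, such that all the forms vanish on their span $S$. Put

$$\tau=\sum_{j=1}^{n+1}u_{j,1}\wedge\dots\wedge u_{j,k-1},\qquad t_0=(\tau,0,\dots,0),\qquad H=\ker\Phi(t_0).$$

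Then $H\models U$ and $S\subseteq H$. A functional $f\in K_S^*$ with $f(t_0)=1$ is not realized by any $x\in H$. So $H\not\models T^*$.

It remains to show that $H\models E_n$. Let $A\le H$ have dimension at most $n$, and let $f\in K_A^*$.

Extend the $u_{j,l}$ to a basis of $V$. Since $k\ge3$, contracting $\tau$ with the coordinate functionals of $u_{j,2},\dots,u_{j,k-1}$ kills all summands except the $j$-th, and gives $\pm u_{j,1}$. If $\tau$ belonged to $\Lambda^{k-1}A$, all these $n+1$ independent vectors would belong to $A$. Hence $t_0\notin K_A$.

Extend $f$ to $K_A\oplus Ft_0$ by $f(t_0)=0$. Lemma 2 gives infinitely many $x\in V$ with $\Phi(t)(x)=f(t)$ for all $t\in K_A\oplus Ft_0$. All of them lie in $H$, and some lie outside $A$. So $H\models E_n$. ∎

**Remark.** Suppose $k\ge3$ and $d\ge2$, and fix independent vectors $c_1,\dots,c_{k-2}$ in a model $V$ of $T^*$. Since $\Phi$ is injective, the forms $\omega_i(c_1,\dots,c_{k-2},\cdot,\cdot)$ make $V/\langle c_1,\dots,c_{k-2}\rangle$ a model of $T_{q,d}$. So $T^*$ is not pseudofinite, yet it is not finitely axiomatizable. Even within this family, finite axiomatizability is strictly stronger than the failure of pseudofiniteness studied in [MT].

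All the finitely axiomatizable theories constructed here have the independence property. We do not decide whether a finitely axiomatizable ω-categorical theory can be stable.
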